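\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{fullpage}
\usepackage{hyperref}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\rho}{\varrho}
\numberwithin{equation}{section}

\newcommand{\Cc}{\mathbf{C}}
\newcommand{\Aa}{\mathbf{A}}
\newcommand{\Oo}{\mathbf{O}}
\newcommand{\Zz}{\mathbf{Z}}
\newcommand{\Qq}{\mathbf{Q}}
\newcommand{\rr}{\mathbf{r}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ME}{\mathbf{ME}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\swan}{Swan}
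\DeclareMathOperator{\sing}{Sing}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{An asymptotic formula for the number of sheaves of bounded conductor}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11G20, 11F70, 11T23, 14H60}
\keywords{$\ell$-adic sheaves, Swan conductor, Howe vectors, cusp forms, vector bundles on curves}

\begin{abstract}
Using Howe vectors and the Langlands correspondence, we prove an asymptotic formula for the number of geometrically irreducible $\ell$-adic middle-extension sheaves of weight $0$ and conductor at most $c$ on a curve over a field with $q$ elements. It holds for all $q$, all curves and all $c$, with absolute constants, and its relative error tends to $0$ as $q^c\to\infty$. Fouvry, Kowalski and Michel had bounded this number by $q^{O(c^6)}$ for $q\gg c^9$. Our formula shows that it is always $O(q^{1+4c^3/27})$, where $4/27$ is optimal, and that it is $q^{2c^3/27+O(c^2)}$ on curves of fixed genus.
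\end{abstract}

\maketitle

\section{Introduction}

A curve over a finite field carries, up to twist, only finitely many irreducible $\ell$-adic sheaves of bounded rank and ramification (see~\cite{EK}). In analytic number theory, rank and ramification are usually combined into one integer, the conductor, which controls the constants in estimates for sums of trace functions. Fouvry, Kowalski and Michel~\cite{FKM} gave an upper bound for the number of sheaves of bounded conductor. In this paper we determine that number asymptotically.

Let $k$ be a field with $q$ elements and $\ell$ a prime not dividing $q$. Let $X/k$ be a smooth geometrically connected curve, whose smooth compactification $Y$ has genus $g$. The conductor of a middle-extension $\bar{\Qq}_\ell$-sheaf $\cF$ on $X/k$ is
$$
\mathbf{c}(\cF)=g+\rank(\cF)+\sum_{x\in\sing(\cF)}\max(1,\swan_x(\cF)),
$$
where $\sing(\cF)\subset Y(\bar k)$ is the set of points at which $\cF$ is ramified. As in~\cite{FKM}, we write $\ME_X(k,c)$ for the set of geometric isomorphism classes of such sheaves that are geometrically irreducible, pointwise pure of weight $0$ and of conductor $\leq c$. It is empty unless $c>g$. The main theorem of~\cite{FKM} is the bound
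$$
|\ME_X(k,c)|\leq Cq^{Bc^6}\qquad\text{for } q\geq 1265c^9,
$$
with absolute constants $B$ and $C$. The best lower bound recorded there is $q^{c-2}$, for the affine line.

To state our result, let $h$ be the class number of $Y$ and $\zeta$ its zeta function, and write $q_v=q^{\deg v}$ for a closed point $v$. Put
$$
\beta_r=\frac{h}{q-1}\,q^{(r^2-1)(g-1)}\zeta(2)\cdots\zeta(r),
$$
and, with $m=c-g$,
$$
\fM(c)=(q-1)\beta_m+\sum_{r=1}^{m-1}\beta_r\sum_{\deg S=m-r}\ \prod_{v\in S}q_v^{r}(q_v-1)(q_v^2-1)\cdots(q_v^r-1),
$$
where $S$ runs over reduced effective divisors on $Y/k$.

\begin{theorem}\label{th-main}
There is an absolute constant $\delta>0$ such that, for every finite field $k$, every curve $X/k$ as above and every integer $c>g$, we have
$$
|\ME_X(k,c)|=\fM(c)\bigl(1+O(q^{-\delta c(c-g)})\bigr).
$$
The implied constant is absolute.
\end{theorem}

The size of the main term is governed by the integers
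$$
e(r)=(g-1)r^2+(m-r)\frac{(r+1)(r+2)}{2}\quad(1\leq r<m),\qquad e(m)=(g-1)m^2+1,
$$
and by their maximum $e^*(g,c)$.

\begin{corollary}\label{cor-main}
\emph{(1)} For all $k$, $X$ and $c$, we have $|\ME_X(k,c)|\ll q^{1+4c^3/27}$. The constant $4/27$ cannot be lowered, even for a fixed field $k$.

\emph{(2)} For all $k$, $X$ and $c>g$, we have
$$
|\ME_X(k,c)|\asymp_g q^{e^*(g,c)},\qquad\text{and}\qquad e^*(g,c)=\tfrac{2}{27}c^3+O_g(c^2).
$$

\emph{(3)} For fixed $k$ and $X$, we have $|\ME_X(k,c)|\sim C_Y\sum_{r=1}^m q^{e(r)}$ as $c\to\infty$, where
$$
C_Y=\Bigl(\frac{hq^{1-g}}{q-1}\Bigr)^2\prod_{i\geq2}\zeta(i)\prod_v\Bigl(1-\frac1{q_v}\Bigr)\Bigl(1+\frac1{q_v}\prod_{i\geq1}(1-q_v^{-i})\Bigr).
$$
\end{corollary}

\begin{remark}
(1) For the affine line and $c=1,\ldots,8$, the exponent $e^*(0,c)$ equals $0$, $2$, $5$, $8$, $14$, $21$, $31$, $44$.

(2) With our definition, the count depends only on $Y$. One may prefer to regard each of the $n$ points of $(Y-X)(\bar k)$ as singular for every sheaf. The count then lies between $|\ME_X(k,c-n)|$ and $|\ME_X(k,c)|$, so the upper bound in (1) and the constant $2/27$ are unaffected.
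\end{remark}

The earlier precise counts known to us fix the rank and the local monodromy. Drinfeld~\cite{Dr} treated unramified sheaves of rank $2$, which led to the conjectures of Deligne~\cite{De15}. Deligne and Flicker~\cite{DF} treated principal unipotent monodromy. Yu~\cite{Yu1} obtained an exact formula for unramified sheaves of any rank $r$ when $g\geq2$, with leading term $q^{(g-1)r^2+1}$ in $q$, and also treated generic tame monodromy~\cite{Yu2}. Abe and Yu~\cite{AY} express tame counts by a $p$-adic Lefschetz formula. Over number fields, and again in fixed rank, cusp forms are counted by conductor in~\cite{BM}, and a sphere-packing bound appears in the appendix of~\cite{BTZ}. In Theorem~\ref{th-main} the rank is unbounded, and on a fixed curve most of the sheaves are wildly ramified. The difficulty of making a Weyl law uniform in the rank was already noted in~\cite{FKM}.

The proof goes as follows. We first construct a local newform theory for the Swan conductor (Theorem~\ref{th-local}), in the spirit of the theory of Jacquet, Piatetski-Shapiro and Shalika~\cite{JPSS} for the Artin conductor. It has no oldform multiplicities. Together with Lafforgue's theorem~\cite{Laf}, it identifies the number of sheaves with bounded Swan conductors with the dimension of one space of cusp forms. That space lies in a space $V$ of functions on a finite set of vector bundles with level structure. We estimate $\dim V$ by counting bundles with a nilpotent endomorphism, a method familiar from work of Chaudouard--Laumon~\cite{CL} and Schiffmann~\cite{Sch}. Finally, we show that a whole family of Eisenstein series imposes few linear conditions on $V$, because its members are, up to scalars, polynomials of small degree in the spectral parameter. This replaces the spectral side of the trace formula, and is what makes uniformity in the rank accessible. The idea of finding cusp forms from the special shape of the Hecke eigenvalues of Eisenstein series goes back to Lindenstrauss and Venkatesh~\cite{LV}.

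\subsection*{Notation}
We identify $\bar{\Qq}_\ell$ with $\Cc$, and write $k_j$ for the extension of $k$ of degree $j$. The letters $A$ and $C$ denote large absolute constants, which may change from line to line. Implied constants are absolute unless we say otherwise. A \emph{composition} of $r$ is a sequence $\rr=(r_1,\ldots,r_t)$ of positive integers with sum $r$, and $t$ always denotes its length. We write $\binom{r}{\rr}$ for the multinomial coefficient and $\nu=\sum_{i<j}r_ir_j$. Note that $\nu\geq(t-1)r/2$. The block upper triangular parabolic subgroup of $\GL_r$ of type $\rr$ is $P=LN$. We write $U$ for the upper unitriangular group. Finally, $Q_j\subset\GL_j$ is the group of matrices with last row $\eta_j=(0,\ldots,0,1)$, and $\GL_j$ is embedded in the upper left corner of $\GL_r$.

\section{Howe vectors and the Swan conductor}\label{sec-local}

In this section only, $F$ is a local field of positive characteristic, with ring of integers $\cO$, maximal ideal $\fp=(\varpi)$ and residue field of order $q$. We identify groups with their $F$-points, and put $G=\GL_r(F)$ and $K=\GL_r(\cO)$. Let $\psi$ be a character of $F$ that is trivial on $\fp$ but not on $\cO$, and put $\psi(u)=\psi(\sum u_{i,i+1})$ for $u\in U$.

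Let $J_0\subset K$ be the group of matrices that are upper unitriangular modulo $\fp$. It has the character $\theta(y)=\psi(\sum y_{i,i+1})$. For $s\geq0$, put
$$
J_s=\{y\in J_0\ :\ \eta_ry\equiv\eta_r\bmod\fp^{s+1}\},\qquad J_\infty=J_0\cap Q_r.
$$
Then
\begin{equation}\label{eq-index}
[K:J_s]=q^{rs}\prod_{i=1}^r(q^i-1).
\end{equation}
We write $\pi^{J_s,\theta}$ for the space of vectors of a representation $\pi$ on which $J_s$ acts by $\theta$. Such vectors are a variant of the Howe vectors used, for instance, in~\cite{Ba}.

For $0\leq j\leq r-1$, let $U_j\subset U$ consist of the matrices that agree with the identity outside the last $j$ columns. Thus $U_0=1$ and $U_{r-1}=U$.

\begin{lemma}\label{lm-support}
Let $f$ be a function on $Q_r$ with $f(uxy)=\psi(u)f(x)\theta(y)$ for $u\in U_j$ and $y\in J_\infty$.

\emph{(1)} The function $f$ is supported on $U_jQ_{r-j}J_\infty$. For $j=r-1$, this set is $UJ_\infty$.

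\emph{(2)} If $j\leq r-2$ and $f$ is left invariant under the unipotent radical of $Q_{r-j}$, then $f=0$.
\end{lemma}

\begin{proof}
(1) The case $j=0$ is trivial. Let $j\geq1$ and $a=r-j$. By induction it suffices to consider $x\in Q_{a+1}$ with $f(x)\neq0$, and after a left translation by $U_j$ we may take $x\in\GL_a$. For a column vector $b\in\cO^a$, let $u(b)$ be the corresponding element of the unipotent radical of $Q_{a+1}$. From $xu(b)=u(xb)x$ we get $\psi(\eta_ab)=\psi(\eta_axb)$ for all $b$. Hence $\eta_ax\equiv\eta_a\bmod\fp$, and so $x\in Q_aJ_\infty$.

(2) On $Q_{r-j}$, the function $f$ is also right invariant under the unipotent radical, which is a normal subgroup. This radical contains an element $y\in J_\infty$ with $\theta(y)\neq1$. So $f$ vanishes on $Q_{r-j}$, and we conclude by (1).
\end{proof}

For an irreducible representation $\pi$ of $G$, let $\swan(\pi)\geq0$ be the Swan conductor of its Langlands parameter~\cite{LRS}. It is the sum of the Swan conductors of the members of the supercuspidal support of $\pi$. We view the factor $\gamma(z,\pi,\psi)$ as a rational function $\gamma(T,\pi)$ of $T=q^z$. Let $i$ be the dimension of the inertia invariants of the parameter, that is, the degree of its $L$-factor. For our $\psi$, the $\eps$-factor is a nonzero multiple of $T^{i-\swan(\pi)}$, and the quotient of $L$-factors has order $-i$ at $T=0$. Therefore
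\begin{equation}\label{eq-order}
\mathrm{ord}_{T=0}\,\gamma(T,\pi)=-\swan(\pi).
\end{equation}

\begin{theorem}[Newforms for the Swan conductor]\label{th-local}
Let $s\geq0$.

\emph{(1)} Let $\pi$ be irreducible and generic. Then $\pi^{J_s,\theta}$ has dimension $1$ if $\swan(\pi)\leq s$, and is zero otherwise. The Whittaker function of a nonzero vector in it is nonzero at the identity.

\emph{(2)} If $\pi$ is parabolically induced from irreducible representations $\pi_1,\ldots,\pi_t$ and $\pi^{J_s,\theta}\neq0$, then $\sum\swan(\pi_i)\leq s$.
\end{theorem}

\begin{proof}
Let $dx$ be the measure on $M_r(F)$ that is self-dual for $\psi(\Tr xy)$, and give $G$ the measure $|\det x|^{-r}dx$. Put $\Phi_s=\vol(J_s)^{-1}\bar\theta\,1_{J_s}$, so that $\pi(\Phi_s)$ is a projector onto $\pi^{J_s,\theta}$.

We first compute the Fourier transform of $\Phi_s$. Let $H\subset M_r(F)$ be the set of $y$ whose first $r-1$ columns are integral, with $y_{i+1,i}\equiv1$ and $y_{j,i}\equiv0\bmod\fp$ for $j>i+1$. Integrating one entry at a time, we find that $\hat\Phi_s(y)$ equals $\psi(\Tr y)$ if $y\in H$ and the last column of $y$ has entries in $\fp^{-s}$, and vanishes otherwise.

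For $y\in H$, expansion along the last column gives
$$
\det(Z-y)=ZC_r(Z)-\sum_{j=1}^ry_{j,r}C_j(Z).
$$
Here the cofactor $C_j\in\cO[Z]$ has degree $<r$, and its reduction modulo $\fp$ has degree exactly $j-1$. So the $C_j$ form an $\cO$-basis of the integral polynomials of degree $<r$. Let $\|y\|$ be the largest absolute value of a coefficient of $\det(Z-y)$. It is also the product of $\max(1,|\lambda|)$ over the eigenvalues $\lambda$ of $y$. We have shown that
\begin{equation}\label{eq-fourier}
\hat\Phi_s(y)=\psi(\Tr y)\,1_H(y)\,1_{\|y\|\leq q^s}.
\end{equation}
In particular $s$ enters only through the characteristic polynomial.

Now let $\sigma_i$ be irreducible supercuspidal representations of $\GL_{r_i}(F)$. Put $b_i=\swan(\sigma_i)$ and $b=\sum b_i$. Let $I_{\mathbf T}$ be the representation induced from $\bigotimes\sigma_iT_i^{-\val\det}$, for $\mathbf T\in(\Cc^\times)^t$. The integer $n_s=\dim I_{\mathbf T}^{J_s,\theta}$ does not depend on $\mathbf T$. For generic $\mathbf T$ the representation $I_{\mathbf T}$ is irreducible. The functional equation of Godement and Jacquet~\cite[Th.~3.3, 3.4]{GJ} then says that, for small $|T|$ and in the sense of matrix coefficients,
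$$
\int_G\hat\Phi_s(y)|\det y|^{(r+1)/2}\,T^{\val\det y}I_{\mathbf T}(y^{-1})\,d^\times y=\prod_i\gamma(TT_i,\sigma_i)\cdot I_{\mathbf T}(\Phi_s).
$$
We take the coefficient of $T^{-b}$ and then the trace. By~\eqref{eq-order},
\begin{equation}\label{eq-trace}
\Tr I_{\mathbf T}(f_s)=\gamma_0\,n_s\prod_iT_i^{-b_i},
\end{equation}
where $\gamma_0\neq0$ is independent of $s$, and where
$$
f_s(x)=\hat\Phi_s(x^{-1})|\det x|^{-(r+1)/2}1_{\val\det x=b}
$$
belongs to $C_c^\infty(G)$. By the formula for induced characters~\cite{vD}, the left side of~\eqref{eq-trace} is the trace of the inducing representation on
$$
f_s^P(l)=\delta_P(l)^{1/2}\int_K\int_Nf_s(\kappa^{-1}ln\kappa)\,dn\,d\kappa.
$$
Comparing coefficients of $\prod T_i^{-b_i}$, we see that $\gamma_0n_s$ is the trace of $\bigotimes\sigma_i$ on the restriction of $f_s^P$ to the set where $\val\det l_i=b_i$ for all $i$.

By a theorem of Deligne~\cite{De76}, the character of a supercuspidal representation is supported on the elements that are compact modulo the center. (In positive characteristic too, it is a locally integrable function~\cite{Le}.) We may therefore restrict further to the open and closed set where all eigenvalues of $l_i^{-1}$ have absolute value $q^{b_i/r_i}\geq1$, for each $i$. On this set, $\|(\kappa^{-1}ln\kappa)^{-1}\|=q^b$. By~\eqref{eq-fourier}, $f_s^P(l)$ then vanishes for $s<b$ and is independent of $s$ for $s\geq b$. Hence the same is true of $n_s$.

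The functor $\pi\mapsto\pi^{J_s,\theta}$ is exact, and its values increase with $s$. So for every subquotient $\pi$ of $I_{\mathbf T}$, the space $\pi^{J_s,\theta}$ is zero for $s<b$ and is constant for $s\geq b$. This proves (2).

For (1), it remains to treat large $s$. Restriction to $Q_r$ is injective on the Whittaker model of $\pi$, and its image contains the compact induction of $\psi$ from $U$ to $Q_r$; see~\cite{GK} and~\cite[\S4]{BZ}. By Lemma~\ref{lm-support}(1), the space $\pi^{J_\infty,\theta}$ is thus the line spanned by the vector that restricts to the function $uy\mapsto\psi(u)\theta(y)$ on $UJ_\infty$, extended by zero. This vector is smooth, so it lies in $\pi^{J_s,\theta}$ for large $s$.
\end{proof}

We recall Shintani's formula~\cite{Shi}. Let $\psi'$ be trivial on $\fp^{-n}$ but not on $\fp^{-n-1}$, and put $x_0=\diag(\varpi^{-(r-1)n},\ldots,\varpi^{-n},1)$. Let $W$ be a right $K$-invariant $\psi'$-Whittaker function that is a Hecke eigenfunction with Satake parameters $\alpha$. Then, for $\omega\in\Zz^r$,
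\begin{equation}\label{eq-shintani}
W(x_0\varpi^\omega)=W(x_0)\,\delta_B(\varpi^\omega)^{1/2}s_\omega(\alpha),
\end{equation}
where $s_\omega$ is the Schur function if $\omega_1\geq\cdots\geq\omega_r$, and is $0$ otherwise.

\begin{lemma}\label{lm-spherical}
Let $\pi$ be irreducible, generic and unramified, and let $a=\diag(1,\varpi,\ldots,\varpi^{r-1})$. If $0\neq\phi\in\pi^{J_0,\theta}$, then $\int_K\pi(\kappa a)\phi\,d\kappa\neq0$.
\end{lemma}

\begin{proof}
Let $W$ be the spherical vector in the $\bar\psi$-Whittaker model of the contragredient $\tilde\pi$. The lines $\pi^{J_0,\theta}$ and $\tilde\pi^{J_0,\bar\theta}$ are dual to each other. So it suffices to show that $\tilde\pi(a^{-1})W$ has nonzero projection on the second line. At the identity, this projection is the average of $\theta(y)W(ya^{-1})$ over $y\in J_0$. Write $y=ub$ with $u\in U\cap K$ and $b\equiv1\bmod\fp$ lower triangular. Then $aba^{-1}\in K$, so $\theta(y)W(ya^{-1})=W(a^{-1})$. This is nonzero by~\eqref{eq-shintani} with $n=-1$.
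\end{proof}

\section{Vector bundles and their automorphisms}\label{sec-bundles}

From now on $F=k(Y)$, with ad\`eles $\Aa$ and integral ad\`eles $\Oo$. We put $G=\GL_r$ and $K=G(\Oo)$, and write $[G]=G(F)\backslash G(\Aa)$, and similarly for other groups. Unless stated otherwise, Haar measures give volume $1$ to the integral points.

An element $x\in G(\Aa)$ defines a vector bundle $E_x$, whose local sections are the row vectors $\eta\in F^r$ with $\eta x_v$ integral. Its degree is $\deg x=\sum_v\deg(v)\val_v(\det x_v)$, and its automorphism group is $G(F)\cap xKx^{-1}$. We write $\mu_{\min}(E)$ and $\mu_{\max}(E)$ for the extreme Harder--Narasimhan slopes of a bundle $E$. Let $[G]^d$ be the part of $[G]$ of degree $d$. Siegel's formula~\cite{DR} states that
$$
\vol([G]^d)=\sum_{\rank E=r,\ \deg E=d}\frac1{|\Aut E|}=\beta_r.
$$
Write $\zeta(z)=Z(q^{-z})$, and put
$$
\rho_r=\beta_rq^{-(g-1)r^2}=\rho_1\zeta(2)\cdots\zeta(r).
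$$

\begin{lemma}\label{lm-beta}
\emph{(1)} We have $C^{-g-1}\leq\rho_1\leq\rho_2\leq\cdots\leq C^{g+1}$.

\emph{(2)} For every composition of $r$, we have $\prod\beta_{r_i}\leq\beta_r\,q^{-(g/3-4)\nu}$.

\emph{(3)} If $0<\tau<1$ and $g(1-\tau)\leq1$, then $(1-\tau)Z(\tau/q)\asymp\rho_1$.

\emph{(4)} The analogue $\beta_a(k_j)$ of $\beta_a$ for $Y\times k_j$ is at most $(C(g+1)j\beta_a)^j$.
\end{lemma}

\begin{proof}
We have $Z(u)=\mathcal L(u)/((1-u)(1-qu))$, where $\mathcal L$ has $2g$ inverse roots of modulus $\sqrt q$, and $\rho_1=\mathcal L(1/q)/(1-1/q)$. This gives (1). It also gives (3), since $|\mathcal L'/\mathcal L|\ll g\sqrt q$ on $[0,1/q]$.

Each of $\rho_1,\zeta(2),\zeta(3),\ldots$ is at most $4(1+q^{-1/2})^{2g}\leq q^{2+5g/3}$. Therefore
$$
\frac{\beta_a\beta_b}{\beta_{a+b}}\leq q^{-(2g-2)ab}\rho_a\leq q^{-(g/3-4)ab},
$$
and (2) follows by induction.

For $0<u<1/q$, the value at $u^j$ of the zeta function of $Y\times k_j$ is $\prod_{\xi^j=1}Z(\xi u)\leq Z(u)^j$. Apply this with $u=q^{-i}$ for $2\leq i\leq a$, and with $u=\tau/q$, where $1-\tau=1/(2j(g+1))$. Using (3) for both curves, we get (4).
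\end{proof}

Let $D=\sum_{v\in S}(s_v+1)v$ be an effective divisor with support $S$, which we also view as a reduced divisor. If $D=0$, we fix an auxiliary closed point $w$ of degree $\leq g+1$. One exists because $Y$ has an effective divisor of degree $g+1$. We choose a rational differential with a simple pole at each point of $S$, or at $w$ if $D=0$. It defines a character $\psi$ of $\Aa/F$ whose components at these points are as in Section~\ref{sec-local}. Put
$$
J=\prod_{v\in S}J_{s_v}\times\prod_{v\notin S}G(\cO_v),
$$
with the character $\theta=\prod_{v\in S}\theta_v$. The principal congruence subgroup $K(D)$ lies in the kernel of $\theta$. We say that a function $f$ on $[G]$ has \emph{type $D$} if $f(xy)=f(x)\theta(y)$ for $y\in J$. Define
$$
\cM_r(0)=(q-1)\beta_r,\qquad\cM_r(D)=\beta_r[K:J]=\beta_r\prod_{v\in S}q_v^{rs_v}\prod_{i=1}^r(q_v^i-1)\quad(D\neq0).
$$
With $\Delta=r+g+\deg D$, our error terms will be
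$$
R(\rr)=\binom r\rr^{|S|}\prod_{i=1}^t\cM_{r_i}(D),\qquad\cR_r(D)=\sum_{\rr,\ t\geq2}\Delta^{At}R(\rr),
$$
where the sum is over compositions of $r$.

\begin{lemma}\label{lm-siegel}
Let $b\leq a$, let $l'\in\GL_b(\Aa)$ have degree $d'$, and let $\Lambda\geq\max(2,g,\deg S,d'-d)$. Let $\Phi\geq0$ be a locally constant function on $M_{a\times b}(\Oo)$ that depends only on the components in $S$, extended by zero to $M_{a\times b}(\Aa)$. Then
$$
\int_{[\GL_a]^d}\ \sum_{\substack{\xi\in M_{a\times b}(F)\\ \rank\xi=b}}\Phi(l^{-1}\xi l')\,dl\ \leq\ C\Lambda\,\beta_a\,q^{ad'-bd+ab(1-g)}\int\Phi.
$$
\end{lemma}

\begin{proof}
Suppose $b<a$. Then equality holds without the factor $C\Lambda$, by the Siegel--Weil mean value theorem~\cite[Ch.~III]{We}. Indeed, the matrices of rank $b$ form one $\SL_a$-orbit, its complement has codimension $\geq2$, and both $\SL_a$ and the stabilizer have Tamagawa number $1$. So the average of the sum over $[\SL_a]$ is the Tamagawa integral of $\xi\mapsto\Phi(l^{-1}\xi l')$, which is $q^{ad'-bd+ab(1-g)}\int\Phi$.

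Suppose $b=a$, and put $n=d'-d$ and $\tau=1-1/\Lambda$. The left side unfolds to the integral of $\Phi$ over the elements of degree $n$ in $\GL_a(\Aa)$. It is thus at most
$$
q^{an}\tau^{-n}\int_{\GL_a(\Aa)}\Phi(y)|\det y|^a\tau^{\deg y}d^\times y.
$$
A place $v\notin S$ contributes $\prod_{i=1}^a(1-\tau^{\deg v}q_v^{-i})^{-1}$ to the integral. At $v\in S$ we use $\tau\leq1$ and $|\det y|^ad^\times y=\prod_{i=1}^a(1-q_v^{-i})^{-1}dy$. We have $\tau^{-n}\leq4$ and
$$
\prod_{v\in S}\prod_{i=1}^a\frac{1-\tau^{\deg v}q_v^{-i}}{1-q_v^{-i}}\leq\exp(2\deg S/\Lambda)\leq e^2.
$$
So we obtain the bound $Cq^{an}Z(\tau/q)\zeta(2)\cdots\zeta(a)\int\Phi$. By Lemma~\ref{lm-beta}(3), this is $\ll\Lambda\rho_aq^{an}\int\Phi$, as required.
\end{proof}

Let $\Theta$ be the character of the permutation representation of $K$ on $K/J$, extended by zero to $G(\Aa)$. It can be evaluated on an automorphism of a vector bundle. We say that a unipotent automorphism $1+\xi$ has \emph{shape} $\rr$ if $r_i=\dim(\ker\xi^i/\ker\xi^{i-1})$. In that case $r_1\geq\cdots\geq r_t$.

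\begin{lemma}[Unipotent automorphisms]\label{lm-unip}
Let $d\geq0$ and $\Lambda\geq2+d+g+\deg S$. Let $\cU(\rr)$ be the sum of $\Theta(\gamma)/|\Aut E|$ over all bundles $E$ of rank $r$ and degree $d$ with $\mu_{\min}(E)\geq0$, and all unipotent $\gamma\in\Aut E$ of shape $\rr$. Then
$$
\cU(\rr)\leq(C\Lambda^2)^{t-1}\prod_i\beta_{r_i}\int_{N(\Oo)}\Theta.
$$
If $D\neq0$, the right side is at most $(C\Lambda^2)^{t-1}R(\rr)$.
\end{lemma}

\begin{proof}
Let $\fg_j$ be the space of matrices supported on the $j$-th block superdiagonal, and put $\fn'=\bigoplus_{j\geq2}\fg_j$. Let $\Xi\subset\fg_1(F)$ consist of the $\xi$ whose blocks $\xi_i\in M_{r_i\times r_{i+1}}(F)$ all have rank $r_{i+1}$. The nilpotent matrices of shape $\rr$ whose flag of kernels is the standard one are the elements of $\Xi+\fn'(F)$. Hence
$$
\cU(\rr)=\int\sum_{\xi\in\Xi}\sum_{z\in\fn'(F)}\Theta(1+x^{-1}(\xi+z)x)\,dx,
$$
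where the integral is over those $x\in P(F)\backslash G(\Aa)$ with $\deg x=d$ and $\mu_{\min}(E_x)\geq0$.

Write $x=nl\kappa$ in the Iwasawa decomposition, with $l=(l_1,\ldots,l_t)$ and $d_i=\deg l_i$. The bundle $E_{l_1}$ is a quotient of $E_x$. If the integrand is nonzero, $\xi_i$ defines a generically surjective map $E_{l_i}\to E_{l_{i+1}}$. Thus $\mu_{\min}(E_{l_i})\geq0$ for all $i$. So the $d_i$ are nonnegative with sum $d$, which leaves at most $\Lambda^{t-1}$ possibilities. We fix one of them and drop the condition on $\mu_{\min}$.

For $\xi\in\Xi$ and $\Phi\geq0$, we claim that
\begin{equation}\label{eq-N}
\int_{[N]}\sum_{z\in\fn'(F)}\Phi(n^{-1}(\xi+z)n)\,dn=\int_{\fn'(\Aa)}\Phi(\xi+z)\,dz,
\end{equation}
if the measures are normalized so that $[N]$ and $[\fn']$ have volume $1$. Each $\xi_i$ has a left inverse. Solving for the blocks from the bottom up, we see that $\mathrm{ad}\,\xi:\fg_j\to\fg_{j+1}$ is onto for $j\geq1$. So $N(\Aa)$ acts transitively on $\xi+\fn'(\Aa)$, and both sides of~\eqref{eq-N} are invariant measures on this space. To compare them, take an id\`ele $y$ whose divisor is effective and large enough. The set $\xi+\bigoplus_{j\geq2}\fg_j(y^{-j}\Oo)$ is stable under the group $1+\bigoplus_{j\geq1}\fg_j(y^{-j}\Oo)$, which maps onto $[N]$. For the characteristic function of this set, both sides equal the number of its rational points. This proves~\eqref{eq-N}.

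We return to our usual measures. Put $\chi_{ij}=r_id_j-r_jd_i+r_ir_j(1-g)$, and let
$$
\Psi(\xi)=\int_{\fn'(\Oo)}\Theta(1+\xi+z)\,dz\qquad(\xi\in\fg_1(\Aa)).
$$
The Iwasawa decomposition contributes the factor $\delta_P(l)^{-1}\vol([N])=\prod_{i<j}q^{-\chi_{ij}}$. After~\eqref{eq-N}, the change of variable $z\mapsto lzl^{-1}$ contributes $\prod_{j\geq i+2}q^{\chi_{ij}}$. So the contribution of $(d_1,\ldots,d_t)$ is at most
$$
\prod_{i<t}q^{-\chi_{i,i+1}}\int\sum_{\xi\in\Xi}\Psi(l_1^{-1}\xi_1l_2,\ldots,l_{t-1}^{-1}\xi_{t-1}l_t)\,dl_1\cdots dl_t,
$$
with $l_i$ running over $[\GL_{r_i}]^{d_i}$. We apply Lemma~\ref{lm-siegel} to $l_1,\ldots,l_{t-1}$ in this order, and then integrate over $l_t$. The powers of $q$ cancel, and we get at most $(C\Lambda)^{t-1}\prod\beta_{r_i}\int\Psi$. Since $\int\Psi=\int_{N(\Oo)}\Theta$, the first assertion follows.

By Burnside's lemma, $\int_{N(\Oo)}\Theta=|N(\Oo)\backslash K/J|$. This is a product over $v\in S$. For $s_v=0$, the Bruhat decomposition over the residue field shows that the local factor is
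$$
\binom r\rr\prod_{i=1}^t\prod_{j=1}^{r_i}(q_v^j-1).
$$
In general the factor is at most $[J_0:J_{s_v}]=q_v^{rs_v}$ times as large. This gives the second assertion.
\end{proof}

Assume now that $r\geq2$. Put $\mu=3g+\deg D$, and choose an integer $d$ with
\begin{equation}\label{eq-d}
3r^2\mu\leq d<3r^2\mu+r.
\end{equation}
Let $\Omega\subset[G]^d$ be the set where $\mu_{\min}(E_x)\geq\mu$. It consists of finitely many $K$-orbits. Let $V$ be the space of functions of type $D$ supported on $\Omega$.

\begin{proposition}\label{pr-V}
We have $|\dim V-\cM_r(D)|\leq\cR_r(D)$.
\end{proposition}

\begin{proof}
We first compare $\vol(\Omega)$ with $\beta_r$. A bundle of degree $d$ outside $\Omega$ has a quotient bundle $E'$ of some rank $a<r$ and degree $d'<a\mu$. Let $E''$ be the kernel. The extensions of $E'$ by $E''$ have total mass $q^{-\chi}/(|\Aut E'||\Aut E''|)$, where
$$
\chi=\chi(Y,\mathcal{H}om(E',E''))=ad-rd'+a(r-a)(1-g)\geq r^2\mu.
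$$
We sum over $d'$, and use $[K:J]\leq q^{r^2\deg D}$. This gives
\begin{equation}\label{eq-tail}
0\leq[K:J](\beta_r-\vol(\Omega))\leq2\sum_{a=1}^{r-1}\beta_a\beta_{r-a}.
\end{equation}

Let $\Theta_\theta$ be the character of the representation of $K$ induced from $\theta$, so that $|\Theta_\theta|\leq\Theta$. Then
$$
\dim V=\sum_{E\in\Omega/K}\frac1{|\Aut E|}\sum_{\gamma\in\Aut E}\Theta_\theta(\gamma).
$$
The characteristic polynomial of each $\gamma$ has coefficients in $k$. We take $\Lambda=2+d+g+\deg S\leq\Delta^A$.

Suppose $D\neq0$. If $\Theta(\gamma)\neq0$, then $\gamma$ is unipotent modulo a point of $S$, and hence unipotent. The identity contributes $[K:J]\vol(\Omega)$. The other elements have a shape with $t\geq2$. The result follows from~\eqref{eq-tail} and Lemma~\ref{lm-unip}.

Suppose $D=0$, so that $\Theta_\theta=1$. The scalars contribute $(q-1)\vol(\Omega)$, to which~\eqref{eq-tail} applies. For the other terms, we fix the characteristic polynomial of $\gamma$ and a root of each of its irreducible factors. Let $j_i$ be the degrees of these factors. By the Jordan decomposition, giving $(E,\gamma)$ is equivalent to giving bundles $E_i$ on $Y\times k_{j_i}$ with unipotent automorphisms, say of shapes $\mathbf a_i$. The bundle $E$ is the sum of the direct images of the $E_i$. So $\mu_{\min}(E_i)\geq0$ and $0\leq\deg E_i\leq d$.

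Let $\rr$ be the composition of $r$ formed by $j_1$ copies of $\mathbf a_1$, then $j_2$ copies of $\mathbf a_2$, and so on. Its length is $t\geq2$, since $\gamma$ is not scalar. For given $(j_i,\mathbf a_i)_i$, there are at most $q^{\sum j_i}\leq2^t(q-1)^t$ characteristic polynomials. By Lemma~\ref{lm-unip} over the fields $k_{j_i}$ and Lemma~\ref{lm-beta}(4), these data contribute at most
$$
\Delta^{At}(q-1)^t\prod_i\beta_{r_i}=\Delta^{At}R(\rr).
$$
Finally, a given $\rr$ arises from at most $4^t$ data: one cuts it into consecutive segments, and chooses for each segment a divisor $j_i$ of its length.
\end{proof}

\section{Proof of the main result}\label{sec-proof}

For $D=\sum_{v\in S}(s_v+1)v$, let $\cN_r(D)$ be the number of geometric isomorphism classes of geometrically irreducible middle-extension sheaves of rank $r$ and weight $0$ that are unramified outside $S$ and have Swan conductor $\leq s_v$ at the points above each $v\in S$. Theorem~\ref{th-main} rests on the following estimate.

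\begin{proposition}[Sheaves with bounded Swan conductors]\label{pr-count}
For all $k$, $Y$, $r\geq1$ and $D\geq0$, we have
$$
|\cN_r(D)-\cM_r(D)|\leq\cR_r(D).
$$
If $g=0$, $r=2$ and $D=2S$ with $\deg S=2$, the left side is moreover $O(q^4)$.
\end{proposition}

We first explain how it implies the results of the introduction.

\begin{proof}[Proof of Theorem~\ref{th-main}]
To a sheaf $\cF$ we attach the divisor $B(\cF)=\sum\max(1,\swan_v(\cF))v$, summed over the closed points where $\cF$ ramifies. The conductor is $\leq c$ if and only if $\rank(\cF)+\deg B(\cF)\leq m$. So consider the pairs $(r,B)$ with $r\geq1$, $B$ effective and $r+\deg B\leq m$. For such a pair, let $S$ be the support of $B$, and put
$$
n=\deg B,\qquad\sigma=\deg S,\qquad j=m-r-\sigma\geq0.
$$
Write $\cN(r,B)=\cN_r(B+S)$, and define $\cM(r,B)$ and $\cR(r,B)$ likewise. Then $\cN(r,B)$ counts the classes of rank $r$ with $B(\cF)\leq B$. We call the pair \emph{principal} if $j=0$, that is, if $B$ is reduced of degree $m-r$. The sum of $\cM(r,B)$ over the principal pairs is $\fM=\fM(c)$.

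Let $a(i)$ be the number of effective divisors of degree $\leq i$. The series $Z(u)$ is dominated coefficientwise by $(1-qu)^{-2g-2}$, so $a(i)\leq2(2cq)^i$. The number of classes of rank $r$ with $B(\cF)=B$ lies between $\cN(r,B)-\sum_{B'<B}\cN(r,B')$ and $\cN(r,B)$. A pair $(r,B')$ with $B'<B$ is not principal. Proposition~\ref{pr-count} therefore gives
\begin{equation}\label{eq-reduce}
\bigl||\ME_X(k,c)|-\fM\bigr|\leq\sum_{(r,B)}a(m-r-n)\bigl(\cR(r,B)+1_{j\geq1}\cM(r,B)\bigr).
\end{equation}
We will also use the identity
\begin{equation}\label{eq-ratio}
\frac{R(\rr)}{\cM_r(D)}=(q-1)^{(t-1)1_{D=0}}\,\frac{\prod\beta_{r_i}}{\beta_r}\prod_{v\in S}\binom r\rr\Big/\binom r\rr_{q_v}.
\end{equation}
The Gaussian multinomial coefficient $\binom r\rr_{q_v}$ is a monic palindromic polynomial of degree $\nu$ in $q_v$, whose coefficients are nonnegative with sum $\binom r\rr$. So it is at least $q_v^\nu$, and also at least $\binom r\rr q_v^{\nu/2}$.

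\emph{Large $c$.} Let $\eps=1/100$, and suppose that $c$ exceeds a large absolute constant. The weights in~\eqref{eq-reduce} have sum $q^{O(m\log c)}$. So it suffices to find an absolute $\delta_1>0$ such that $\cR=\cR(r,B)$, and also $\cM=\cM(r,B)$ when $j\geq1$, are at most $\fM q^{-\delta_1cm}$.

By~\eqref{eq-ratio} and Lemma~\ref{lm-beta}(2), we have $R(\rr)\leq\cM q^{-(g/3+\sigma/2-5)\nu}$. Moreover $\Delta\leq2c$, there are at most $r^{t-1}$ compositions of length $t$, and $\nu\geq(t-1)r/2$. It follows that
\begin{equation}\label{eq-R}
\cR\leq\cM q^{O(c^2)}\ \text{ always},\qquad\cR\leq\cM q^{-\eps cr/10}\ \text{ if } g+\sigma\geq\eps c.
\end{equation}

Assume first that $g\geq\eps c$. If $r\leq\eps m$, then
$$
\cM\leq\beta_rq^{1+mr(r+3)/2}\leq\beta_rq^{3\eps^2m^3},\qquad\fM\geq\beta_m\geq\beta_rq^{(g-1)(m^2-r^2)}.
$$
Thus $\cR\leq\cM\leq\fM q^{-\eps cm^2/2}$. If $r>\eps m$, we compare with the principal pair $(r+j,S)$. Since $\beta_{r+j}\geq\beta_rq^{(g-1)jr}$ and $n\leq\sigma+j$, we have
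$$
\cM\leq\cM(r+j,S)\,q^{-(g-2)jr}\leq\fM q^{-(g-2)jr}.
$$
Together with~\eqref{eq-R}, this suffices.

Assume next that $g<\eps c$. By Lemma~\ref{lm-beta}(1),
\begin{equation}\label{eq-upper}
\log_q\cM\leq(g-1)r^2+rn+\sigma r(r+1)/2+O(c).
\end{equation}
By the Weil bound, $Y$ has a closed point of every degree $\geq\eps c$. Taking such a point as $S$, we get
\begin{equation}\label{eq-lower}
\log_q\fM\geq(g-1)r^2+(m-r)r(r+3)/2-O(c)\qquad\text{whenever } m-r\geq\eps c.
\end{equation}
The choice $r=\lfloor m/2\rfloor$ shows that $\fM\geq q^{c^3/20}$. For a pair with $\min(r,\sigma)\leq\eps c$, the bounds~\eqref{eq-R} and~\eqref{eq-upper} give $\cM,\cR\leq q^{c^3/50}$, which suffices. For any other pair, \eqref{eq-upper} and~\eqref{eq-lower} give $\cM\leq\fM q^{-jr(r+1)/2+O(c)}$, and~\eqref{eq-R} gives $\cR\leq\cM q^{-\eps^2c^2/10}$. This suffices as well.

\emph{Bounded $c$.} Implied constants may now depend on $c$, and we may assume that $q$ is large. Then $\rho_r\asymp1$ and $\fM\asymp q^{e^*}$, where $e^*=e^*(g,c)$. It suffices to show that the error is $O(q^{e^*-1})$.

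For given $(r,n,\sigma)$ there are $O(q^\sigma)$ divisors $B$. The sum of $a(m-r-n)\cM(r,B)$ over them is $O(q^f)$, with
$$
f=(g-1)r^2+rn+\sigma\frac{r^2+r+2}2+(m-r-n)+1_{n=0}.
$$
We have $f=e(r)$ for principal pairs. For the others,
$$
e(r)-f=j\,\frac{r^2+r+2}2+(m-r-n)(r-1)-1_{n=0}\geq1.
$$
It remains to treat the terms $\cR$, which vanish for $r=1$. By~\eqref{eq-ratio}, we have $\cR\ll\cM/q$ if $2g-2+\sigma\geq1$. (When $\sigma=0$, this uses $g\geq2$ and $t-1\leq\nu$.) Two cases are left, both with $r\geq2$.

If $g\leq1$ and $n=0$, then $\cR\ll q^{gr}$. The contribution to~\eqref{eq-reduce} is $O(q^{m-2+2g})$, and $m-2+2g<3m-4+g=e(1)$.

If $g=0$ and $\sigma\in\{1,2\}$, then $\cR\ll q^{rn+(\sigma-1)r}$. The contribution is $O(q^{f'})$ with $f'=r(c-r)+(\sigma-1)r+\sigma$. When $c-r\geq3$, we have
$$
e(r)-f'\geq(c-r-2)(r^2+r+2)/2\geq1.
$$
When $c-r\leq2$ and $\sigma=1$, we have $f'\leq2c-3<3c-4=e(1)$. When $c-r=\sigma=2$, we have $f'=3c-4$, which is less than $e(2)=6c-16$ unless $c=4$. In that last case, the second assertion of Proposition~\ref{pr-count} lets us replace $\cR$ by $O(q^4)$. The contribution is then $O(q^6)$, while $e^*=8$.
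\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-main}]
(1) There are at most $4^cq^n$ effective divisors of any degree $n\leq m$, so $\fM(c)\leq C^cq^{e^*}$. If $r\geq4$ or $r=m$, then
$$
e(r)\leq1+(c-1-r)r^2\leq1+\tfrac4{27}(c-1)^3.
$$
Otherwise $r=1$, $2$ or $3$, and $e(r)$ is at most $3c-4$, $6c-16$ or $10c-39$ respectively. Hence $e^*\leq1+4c^3/27$ for every integer $c$, and $e^*\leq4c^3/27-c^2/3$ for large $c$. This proves the bound. For optimality, take a hyperelliptic curve of large genus $g$ over $k$, and $c=3g$. Then $\fM(c)\geq(q-1)\beta_{2g}\geq q^{(4g^2-1)(g-1)}$.

(2) and (3). For bounded $c$, the estimate in (2) was seen above when $q$ is large, and is trivial when $q$ is bounded. Let $c$ be large in terms of $g$. We have $e(r)=(c-r)r^2/2+O_g(c^2)$. This gives the estimate for $e^*$, and shows that only the range $c/2\leq r\leq3c/4$ matters in $\fM(c)$ and in $\sum q^{e(r)}$. Put $\alpha_r(v)=\prod_{i\leq r}(1-q_v^{-i})$. Then
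$$
\prod_v(1+\alpha_r(v)u^{\deg v})=Z(u)H_r(u),
$$
where the Euler product $H_r$ converges absolutely and is $O_g(1)$ for $|u|\leq q^{-2/3}$. So the coefficient of $u^n$ is $\rho_1H_r(1/q)q^n+O_g(q^{2n/3})$. The $r$-th term of $\fM(c)$ is therefore
$$
q^{e(r)}\bigl(\rho_r\rho_1H_r(1/q)+O_g(q^{-(m-r)/3})\bigr).
$$
We have $\rho_r\rho_1H_r(1/q)=C_Y(1+O_g(2^{-r}))$ and $C_Y\asymp_g1$. This proves (3), uniformly for curves of genus $g$. For $r<m$, the function $e(r)$ is an integer-valued cubic polynomial, and takes each value at most three times. So $\sum q^{e(r)}\asymp q^{e^*}$, and (2) follows.
\end{proof}

We turn to Proposition~\ref{pr-count}. By class field theory, $\cN_1(D)$ is the order of the degree zero ray class group modulo $D$, which is $\cM_1(D)$. So let $r\geq2$, and keep the notation of Section~\ref{sec-bundles}.

We use Lafforgue's theorem~\cite[Th.~VI.9, Cor.~VII.5, Th.~VII.6]{Laf}. It gives a bijection between the cuspidal representations of $G(\Aa)$ with central character of finite order and the irreducible $\ell$-adic representations of $\mathrm{Gal}(\bar F/F)$ of rank $r$ that are unramified almost everywhere and have determinant of finite order. The bijection is compatible with twists and with the local correspondence, and these Galois representations are pure of weight $0$.

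By a \emph{twist} of $\pi$ we mean $\pi\otimes\lambda^{\deg}$ with $\lambda\in\Cc^\times$. Let $\cN'_r(D)$ be the number of twist classes of cuspidal representations that are unramified outside $S$ and satisfy $\swan(\pi_v)\leq s_v$ for $v\in S$. Every irreducible sheaf has a twist with determinant of finite order. It is geometrically irreducible if and only if no nontrivial twist fixes it. Two geometrically irreducible sheaves are geometrically isomorphic if and only if they are twists of each other. (For these facts, see~\cite[\S2.1]{Yu1}.) So $\cN_r(D)$ is the number of classes counted by $\cN'_r(D)$ that are fixed by no nontrivial twist.

Let $x_0\in G(\Aa)$ have component $1$ at each $v\in S$, and at each $v\notin S$ the component attached to $\psi_v$ in~\eqref{eq-shintani}. Its degree is
$$
d_0=-\tbinom r2(2g-2+\deg S).
$$
For a smooth function $\phi$ on $[G]$, let $W_\phi(x)$ be the average of $\phi(ux)\bar\psi(u)$ over $u\in[U]$. Let $\cC^d$ be the space of cuspidal functions of type $D$ supported on $[G]^d$.

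\begin{lemma}[Cusp forms]\label{lm-cusp}
For $d$ as in~\eqref{eq-d}, we have $\cC^d\subset V$. Moreover, $\dim\cC^d=\cN'_r(D)$ if $d\equiv d_0\bmod r$, and $\dim\cC^d=\cN_r(D)$ if $d\equiv d_0+1\bmod r$.
\end{lemma}

\begin{proof}
The inclusion is Harder's argument~\cite{Ha}. Suppose that $E_x$ has a subbundle $E''$ with quotient $E'$, and that $\mu_{\min}(E'')-\mu_{\max}(E')>2g-2+\deg D$. By Serre duality, $H^1(Y,\mathcal{H}om(E',E'')(-D))=0$. For the corresponding maximal parabolic subgroup, this means that
$$
N(\Aa)=N(F)\bigl(N(\Aa)\cap xK(D)x^{-1}\bigr).
$$
So a cusp form of type $D$ equals its constant term at $x$, and vanishes there. On the support of such a form, consecutive slopes therefore differ by at most $\mu$. Hence $\mu_{\min}(E_x)\geq d/r-(r-1)\mu\geq\mu$.

Fix an id\`ele $z$ of degree $1$, and let $\cC$ be the space of cuspidal functions of type $D$ that are invariant under $z$. It is the sum of the spaces $\cC^d$ over $d$ modulo $r$. Cuspidal representations are generic and occur with multiplicity one~\cite{Sha}. By Theorem~\ref{th-local} and~\eqref{eq-shintani}, the space $\cC$ thus has a basis $(\phi_\pi)$ with $W_{\phi_\pi}(x_0)=1$. It is indexed by the $\pi$ that satisfy our local conditions and on which $z$ acts trivially.

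An $r$-th root of unity $\xi$ acts on $\cC$ by multiplication by the function $\xi^{\deg x-d_0}$. It sends $\phi_\pi$ to $\phi_{\pi\otimes\xi^{\deg}}$. So $\cC$ is a permutation representation, whose orbits are the twist classes, and $\cC^d$ is its eigenspace for the character $\xi\mapsto\xi^{d-d_0}$. An orbit contributes one dimension to $\cC^d$ if this character is trivial on its stabilizer, and none otherwise.
\end{proof}

Let $\pi=\pi_1\otimes\cdots\otimes\pi_t$ be a cuspidal representation of $L(\Aa)$. For $\lambda\in(\Cc^\times)^t$, let $I(\pi,\lambda)$ be the representation induced from $\bigotimes\pi_i\lambda_i^{\deg}$. For $\lambda$ in a nonempty open set, the Eisenstein series converge absolutely and map $I(\pi,\lambda)$ equivariantly to functions on $[G]$; see~\cite[II.1.5]{MW}. We consider only such $\lambda$.

\begin{lemma}[Eisenstein series]\label{lm-eis}
As $\lambda$ varies, the restrictions to $\Omega$ of the Eisenstein series of type $D$ coming from $I(\pi,\lambda)$ span a space of dimension at most $\Delta^{At}$. This space is zero unless all $\pi_i$ are unramified outside $S$ and $\sum_i\swan(\pi_{i,v})\leq s_v$ for all $v\in S$.
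\end{lemma}

\begin{proof}
The second assertion follows from Theorem~\ref{th-local}(2). For the first, suppose to begin with that $D\neq0$. We claim that if $H^1(Y,E_x(-D))=0$, there is a homogeneous polynomial $p_x$ of degree $\deg x-d_0$, depending only on $x$ and $\pi$, such that
\begin{equation}\label{eq-poly}
\phi(x)=W_\phi(x_0)\,p_x(\lambda)
\end{equation}
for every Eisenstein series $\phi$ of type $D$ coming from $I(\pi,\lambda)$.

By the hypothesis, $E_x$ has a global section with any prescribed restriction to $D$. After multiplying $x$ by $G(F)$ on the left, we may thus assume that its last row is integral everywhere, and is congruent to $\eta_r$ modulo $D$. After multiplying by $J$ on the right, we may assume that $x_v\in Q_r(F_v)$ for all $v\in S$.

For such $x$, the Fourier expansion of Piatetski-Shapiro and Shalika~\cite{Sha},
\begin{equation}\label{eq-expansion}
\phi(x)=\sum_{\gamma\in U(F)\backslash Q_r(F)}W_\phi(\gamma x),
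\end{equation}
holds even though $\phi$ is not cuspidal. (For general $x$ there are degenerate terms; compare~\cite[\S3]{Ya}.) Indeed, let $\phi_j(x)$ be the average of $\phi(ux)\bar\psi(u)$ over $[U_j]$, so that $\phi_0=\phi$ and $\phi_{r-1}=W_\phi$. For $j\leq r-2$, Fourier expansion along the unipotent radical of $Q_{r-j}$ gives
$$
\phi_j(x)=\phi_j^0(x)+\sum_{\gamma\in Q_{r-j-1}(F)\backslash\GL_{r-j-1}(F)}\phi_{j+1}(\gamma x),
$$
where $\phi_j^0$ is the constant term of $\phi_j$ along that radical. The sum can be restricted to a finite set depending only on $x$ and $J$. As a function of $x_v\in Q_r(F_v)$, for any one $v\in S$, the term $\phi_j^0$ satisfies the hypotheses of Lemma~\ref{lm-support}(2). So it vanishes, and~\eqref{eq-expansion} follows by induction on $j$.

Consider one term $W_\phi(\gamma x)$. At $v\in S$, Lemma~\ref{lm-support}(1) shows that it vanishes unless $\gamma x_v\in U(F_v)J_\infty$. In that case $\det(\gamma x_v)$ is a unit, and the component at $v$ contributes a root of unity independent of $\phi$. At $v\notin S$, write $\gamma x_v\in U(F_v)x_{0,v}\varpi_v^{\omega_v}G(\cO_v)$. The function $\phi$ is a Hecke eigenfunction at $v$, and its Satake parameters are those of the $\pi_{i,v}$ multiplied by $\lambda_i^{\deg v}$. So~\eqref{eq-shintani} applies. Since $\gamma x$ has the same last row as $x$, the last entry of $\omega_v$ is nonnegative. Hence $s_{\omega_v}$ is either zero or a polynomial, of degree $|\omega_v|$ equal to the sum of the entries of $\omega_v$. Finally, $\sum_{v\notin S}|\omega_v|\deg v=\deg x-d_0$. This proves~\eqref{eq-poly}.

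Every $x\in\Omega$ satisfies the hypothesis of the claim, as $\mu>2g-2+\deg D$. So the restriction of $\phi$ to $\Omega$ is a linear combination of the coefficients of $p_x$, viewed as functions of $x$. There are at most $(d-d_0+1)^{t-1}\leq\Delta^{At}$ of them.

Suppose now that $D=0$. By continuity, we may restrict to the dense set of $\lambda$ for which the component of $I(\pi,\lambda)$ at the auxiliary point $w$ is irreducible, and hence generic. By Theorem~\ref{th-local} and Lemma~\ref{lm-spherical}, an unramified Eisenstein series can be written as
$$
\phi(x)=\int_{G(\cO_w)}\phi'(x\kappa a)\,d\kappa,
$$
where $\phi'$ is an Eisenstein series from $I(\pi,\lambda)$ of type $D'=w$. For $x\in\Omega$, the bundle $E_{x\kappa a}$ contains $E_x$, because $a$ is integral. Since $\mu=3g>2g-2+\deg w$, it follows that $H^1(Y,E_{x\kappa a}(-w))=0$. All these bundles have the same degree $d+\binom r2\deg w\leq\Delta^A$. So we can apply~\eqref{eq-poly} to $\phi'$, and conclude as before.
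\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr-count}]
Lemma~\ref{lm-cusp} with $d\equiv d_0\bmod r$ and Proposition~\ref{pr-V} give
\begin{equation}\label{eq-upperN}
\cN_r(D)\leq\cN'_r(D)\leq\cM_r(D)+\cR_r(D).
\end{equation}
This also holds for $r=1$.

For the lower bound, take $d\equiv d_0+1\bmod r$. A function $f\in V$ that is orthogonal to all the Eisenstein series of Lemma~\ref{lm-eis} with $t\geq2$ is cuspidal. To see this, unfold the inner products, and expand them as Laurent series in $\lambda$. One finds that, for every proper $P$, the constant term $f_P$ is orthogonal to all cusp forms on $L$ in each multidegree. If $P$ is minimal with $f_P\neq0$, then $f_P$ is itself cuspidal on $L$, which forces $P=G$.

Twisting the $\pi_i$ only translates $\lambda$. So Lemma~\ref{lm-eis} gives
\begin{equation}\label{eq-codim}
0\leq\dim V-\cN_r(D)\leq\sum_{\mathbf a=(a_1,\ldots,a_u),\ u\geq2}\Delta^{Au}\prod_{i=1}^u\cN'_{a_i}(D),
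\end{equation}
where $\mathbf a$ runs over compositions of $r$. We insert~\eqref{eq-upperN} for each $a_i$ and expand the product. Each resulting term corresponds to a composition $\rr$ that refines $\mathbf a$. It is at most $\Delta^{At}R(\rr)$, because the product of the multinomial coefficients of the pieces is at most $\binom r\rr$. A given $\rr$ refines at most $2^t$ compositions. Hence the right side of~\eqref{eq-codim} is at most $\cR_r(D)$, after increasing $A$. With Proposition~\ref{pr-V}, this proves the first assertion.

Finally, let $g=0$, $r=2$ and $D=2S$ with $\deg S=2$. Then $\Delta\ll1$, $\beta_1\asymp q^{-1}$ and $[K:J]\leq q^{10}$. We revisit the three sources of error. The term~\eqref{eq-tail} is $O(1)$.

Next, $\int_{N(\Oo)}\Theta$ is $[K:J]$ times the probability that $\kappa^{-1}n\kappa\in J$, for random $\kappa\in K$ and $n\in N(\Oo)$. At $v\in S$, this event implies that $ab\in\fp_v^2$, where $a$ is the lower left entry of $\kappa^{-1}$ and $b$ is the upper right entry of $n$. That has probability at most $3q_v^{-2}$. So Lemma~\ref{lm-unip} gives $\cU(1,1)\ll q^{-2+10-4}=q^4$.

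Lastly, by Lemma~\ref{lm-eis}, only pairs of characters with $\swan(\pi_{1,v})+\swan(\pi_{2,v})\leq1$ for $v\in S$ contribute to~\eqref{eq-codim}. Up to twists, their number is at most
$$
\sum_{S=S_1\sqcup S_2}\cM_1(S+S_1)\,\cM_1(S+S_2)\ll q^4.\qedhere
$$
\end{proof}

\section{Comments}

(1) The proof of Theorem~\ref{th-main} also describes a typical sheaf. All but a proportion $O(q^{-\delta c(c-g)})$ of the classes in $\ME_X(k,c)$ come from principal pairs. They have conductor exactly $c$, and all their Swan conductors are at most $1$. On a fixed curve, almost all of them have rank $(2/3+o(1))c$ and $(1/3+o(1))c$ singular points as $c\to\infty$.

(2) Proposition~\ref{pr-count} also applies when the ramification is fixed and the rank grows. If $Y$ and $D$ are fixed, with $2g-2+\deg S>0$, then
$$
\cN_r(D)\sim\cM_r(D)\qquad\text{as } r\to\infty.
$$
Indeed, for a composition with $t\geq2$, put $j=r-\max r_i\geq t-1$. Then $\nu\geq jr/2$ and $\binom r\rr\leq r^j$, and at most $2r^j$ compositions have a given value of $j$. By~\eqref{eq-ratio} and Lemma~\ref{lm-beta}(1),
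$$
\frac{\cR_r(D)}{\cM_r(D)}\leq\sum_{j\geq1}\bigl(r^{O_{Y,D}(1)}q^{-r/2}\bigr)^j,
$$
which tends to $0$. In particular, every hyperbolic curve over $k$ carries geometrically irreducible tame lisse sheaves of every sufficiently large rank. The existence of sheaves of every large rank is asked about in~\cite[\S4]{FKM}, where the question is credited to Venkatesh.

(3) We have not tried to optimize $\delta$, and we do not obtain an exact formula. Unlike the argument of~\cite{FKM}, which needs only the Riemann Hypothesis over finite fields, ours depends on the Langlands correspondence for both the upper and the lower bound.

\end{document}
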